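\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\bX}{\mathbf X}
\newcommand{\sH}{\mathsf H}
\newcommand{\sP}{\mathsf P}
\newcommand{\sT}{\mathsf T}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Res}{\operatorname{Res}}

\begin{document}

\title{The mean value of $L(\frac12,\chi)$ over any function field of odd characteristic, with an error exponent below $1/6$}
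\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Florea evaluated the sum of $L(1/2,\chi_D)$ over monic square-free $D\in\F_q[T]$ of degree $2g+1$, with an error $O(|D|^{1/4+\epsilon})$. For every odd $q$, we show that the expansion continues with a term of size $|D|^{1/5}\log^2|D|$ and a term of size at most $|D|^{3/16}\log|D|$. The remaining error is $O(|D|^{1/6-\delta})$, where $\delta>0$ is an absolute constant. We obtain the same exponent over every global function field of odd characteristic, with arbitrary conditions at finitely many places. In positive genus, the formula also contains terms indexed by the zeros of the zeta function of the field.
\end{abstract}

\section{Introduction}

Fix an odd prime power $q$, and let $\mathcal H_{2g+1}$ be the set of monic square-free polynomials of degree $2g+1$ in $\F_q[T]$. This paper concerns the behaviour, as $g\to\infty$, of
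\[
\sum_{D\in\mathcal H_{2g+1}}L\big(\tfrac12,\chi_D\big)
\]
and of its analogue over other function fields. Write $|D|=q^{2g+1}$. The main term is due to Andrade and Keating \cite{AK}. For prime $q\equiv1\pmod4$, Florea \cite{Fl} discovered a second term, of size $|D|^{1/3}\log|D|$, and reduced the error to $O(|D|^{1/4+\epsilon})$. Jung \cite{J1} obtained this error term for all odd $q$. He also showed that the coefficients of the second term depend on $g$ modulo $3$, Florea's polynomial being their average.

We find the next terms. Say that a function on the integers has \emph{type} $(d,m)$ if it is a polynomial of degree at most $d$ on each residue class modulo $m$.

\begin{theorem}\label{thm1}
There is an absolute constant $\delta>0$ such that, for every odd prime power $q$,
\begin{align*}
\sum_{D\in\mathcal H_{2g+1}}L\big(\tfrac12,\chi_D\big)&=\frac{C(1)}{2\zeta(2)}q^{2g+1}\Big[2g+2+\frac4{\log q}\frac{C'}{C}(1)\Big]\\
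&\quad+q^{2g/3}R_1(g)+q^{2g/5}R_2(g)+q^{3g/8}R_3(g)+O_q\big(q^{2g(1/6-\delta)}\big).
\end{align*}
Here $\zeta(s)=(1-q^{1-s})^{-1}$, $C(s)=\prod_P\big(1-|P|^{-s}(|P|+1)^{-1}\big)$, and $R_1,R_2,R_3$ have types $(1,3)$, $(2,5)$, $(1,8)$. On at least one class modulo $5$, the degree of $R_2$ is exactly $2$.
\end{theorem}

Thus the true order of the error in \cite{J1} is $|D|^{1/5}\log^2|D|$. The proof works for any base curve. Let $K$ be a function field with constant field $\F_q$, and write its zeta function as
\[
\cZ(u)=\frac{\prod_\omega(1-\omega u)^{m_\omega}}{(1-u)(1-qu)},\qquad|\omega|=\sqrt q .
\]
For a quadratic Hecke character $\chi$ of $K$, let $c(\chi)$ be the degree of its conductor. This number is even.

\begin{theorem}\label{thm2}
There is an absolute constant $\delta>0$ with the following property. Let $K$ be a global function field of odd characteristic, and let $\Phi(\chi)$ be any function of the local components of $\chi$ at finitely many places. Then
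\begin{align*}
\sum_{c(\chi)=2n}\Phi(\chi)L\big(\tfrac12,\chi\big)&=q^{2n}P_0(n)+q^{2n/3}P_1(n)+\sum_\omega\omega^nU_\omega(n)\\
&\quad+q^{2n/5}P_2(n)+q^{3n/8}P_3(n)+O_{K,\Phi}\big(q^{2n(1/6-\delta)}\big),
\end{align*}
where $P_0,P_1,P_2,P_3$ have types $(1,1)$, $(1,3)$, $(2,5)$, $(1,8)$, and $U_\omega$ is a polynomial of degree less than $2m_\omega$.
\end{theorem}

Over $\mathbb Q$, the first moment was found by Jutila \cite{Ju}, and its error term was studied by Goldfeld and Hoffstein \cite{GH} and by Young \cite{Yo}. Under the Riemann and Lindel\"of hypotheses, a secondary term has been separated by \v Cech over $\mathbb Q$ and by Gao and Zhao \cite{GZ} over $\mathbb Q(i)$. The continuation of multiple Dirichlet series by functional equations and convexity was developed by Diaconu, Goldfeld and Hoffstein \cite{DGH}.

Over $\F_q(T)$, polynomials of even degree are treated in \cite{J2}. For a general function field, Fisher and Friedberg \cite{FF} constructed the quadratic double Dirichlet series, and Thunder \cite{Th} estimated sums of products and quotients of quadratic $L$--functions. Diaconu and Twiss \cite{DT} predicted secondary terms in higher moments. The main terms of those moments are known when $q$ is large \cite{BDPW,MPPR}.

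In our argument, the Riemann hypothesis and the functional equations lead to the exponent $1/6$ and stop there. The obstacle is a fourth moment, whose group of functional equations is the infinite Weyl group of type $D_4^{(1)}$. Over $\F_q(T)$, series of this type were continued in \cite{BD,DPP}. We need them over an arbitrary curve, with twists, and with a bound that is polynomial in the twist for every $q$. To this end we use the local factors of Diaconu and Pa\c sol \cite{DP}, in the form given by Sawin \cite{Sa}, and their relation to Nichols algebras \cite{KS,SW}.

The constant $\delta$ is effective but very small, and we do not claim that the exponent is optimal. We also do not prove that $R_3$ or the $U_\omega$ are nonzero.

\section{Preliminaries and background}

Let $K$ be the function field of a smooth projective curve $\mathcal C$ of genus $g_K$. A place $v$ has degree $d(v)$ and norm $|v|=q^{d(v)}$. For a finite set $S$ of places, put $d(S)=\sum_{v\in S}d(v)$. Given a complex variable $x$, we write
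\[
X=\sqrt q\,x,\qquad x^*=1/(qx),
\]
and likewise for $y$. The \emph{exponent} of a complex number $z$ is $-\log_q|z|$.

\emph{In a formula attached to a single place $v$, we put $p=|v|$, and each variable stands for its $d(v)$-th power.} For example, such a formula has $X=\sqrt p\,x$ and $x^*=1/(px)$.

\subsection{Basic facts about quadratic characters and their $L$--functions}

The Hilbert symbol identifies $V_v=K_v^\times/K_v^{\times2}$, a group of order $4$, with its dual. It also identifies $\Gamma=K^\times/K^{\times2}$ with the group of Hecke characters of order at most $2$. Put $\chi(v)=0$ if $\chi$ is ramified at $v$, and let
\[
\cL(y,\chi)=\prod_v\big(1-\chi(v)y^{d(v)}\big)^{-1},\qquad L(s,\chi)=\cL(q^{-s},\chi).
\]
At most $2^{2g_K+1}$ characters have a given conductor. The two constant classes $\chi_\pm\in\Gamma$ have $\cL(y,\chi_\pm)=\cZ(\pm y)$. Every $\chi\in\Gamma$ satisfies
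\begin{equation}\label{fe}
\cL(y,\chi)=Y^{2g_K-2+c(\chi)}\cL(y^*,\chi).
\end{equation}
For $\chi\ne\chi_\pm$, Weil's theorem says that $\cL(y,\chi)$ is a polynomial whose zeros lie on $|Y|=1$. The $m$-th power sum of these zeros is $O_K(\min(q^{m/2},1+c(\chi)))$. This gives, in the usual way,
\begin{equation}\label{lind}
\cL(y,\chi)\ll_{K,\epsilon}q^{\epsilon c(\chi)}\qquad(|Y|\le1,\ \chi\ne\chi_\pm).
\end{equation}

Let $\cZ_S$ be $\cZ$ without its Euler factors in $S$. Its zeros lie on $|u|=q^{-1/2}$ or on $|u|=1$. Suppose that $\lambda_v=\prod_i(1-\mu_i)^{-m_i}\lambda_v'$ for finitely many nonconstant monomials $\mu_i$ and integers $m_i$, where $\lambda_v'=1+O(p^{-1-\epsilon})$. We then define the meromorphic function
\[
{\prod}^*\lambda_v=\prod_i\cZ_S(\mu_i)^{m_i}\prod_{v\notin S}\lambda_v' .
\]
It does not depend on the chosen factorization.

We often use the following form of convexity. A holomorphic function on a connected Reinhardt domain is given by a single Laurent series, and that series converges on the logarithmically convex hull of the domain. By Cauchy's inequalities, locally uniform bounds pass to the hull.

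\subsection{Local functional equations and a preliminary lemma}

Fix a uniformizer $\varpi$ at each place. For $i,j\in\mathbb Z/2$, let $e_{ij}$ be the function on $V_v$ that sends $\varpi^mu$, with $u$ a unit, to $(\frac uv)^j$ if $m\equiv i\pmod 2$ and to $0$ otherwise. These four functions form a basis. We abbreviate
\[
(f_0,f_1,f_2)=f_0e_{00}+f_1e_{10}+f_2e_{01}.
\]
This function equals $f_0+f_2\chi(v)$ if $\chi$ is unramified at $v$, and $f_1$ otherwise. The Fourier transform $\hat f(a)=\frac12\sum_b(a,b)_vf(b)$ is an involution, and it interchanges $f_1$ and $f_2$.

For a function $\Phi$ on $\prod_{v\in S}V_v$ and functions $\phi_v$ on $V_v$, put
\[
Z(\Phi;\phi)=\sum_{\chi\in\Gamma}\Phi(\chi)\prod_{v\notin S}\phi_v(\chi).
\]
We may enlarge $S$ by absorbing finitely many $\phi_v$ into $\Phi$. We do so without comment whenever $p$ has to be large.

Let $R_Y$ multiply a function on $V_v$ by $(1-\chi(v)y)/(1-\chi(v)y^*)$ at unramified $\chi$, and by $Y$ at ramified $\chi$. This operator is holomorphic for $|Y|>q^{-1/2}$, and
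\begin{equation}\label{R}
(1-y^{*2})R_Y(f_0,f_1,f_2)=\Big((1-\tfrac1p)f_0+(y^*-y)f_2,\ \ Y(1-y^{*2})f_1,\ \ (1-\tfrac1p)f_2+(y^*-y)f_0\Big).
\end{equation}
Let $\hat R_X$ be the conjugate of $R_X$ by the Fourier transform. These operators act on $\Phi$ at all places of $S$ at once.

The next three functions are local factors of twisted Weyl group multiple Dirichlet series of type $A_2$; compare \cite{CG,FF}. With $\Delta=(1-x^2)(1-y^2)(1-px^2y^2)$, put
\begin{align*}
\Delta\psi_0&=\big(1-x^2y^2,\ \ x(1-y^2),\ \ y(1-x^2)\big),\\
\Delta\psi_1&=\big(x(1-y^2)+pxy^2(1-x^2),\ \ 1-y^2,\ \ pxy^3(1-x^2)\big),\\
\Delta\psi_2&=\big(y(1-x^2)+px^2y(1-y^2),\ \ px^3y(1-y^2),\ \ 1-x^2\big).
\end{align*}

\begin{lemma}\label{psi}
Let $\Psi(X,Y,a,b)=\psi_0+a\psi_1+b\psi_2$. Its Fourier transform is $\Psi(Y,X,b,a)$, and
\[
R_Y\Psi(X,Y,a,b)=\Psi(XY,Y^{-1},Ya,b),\qquad\hat R_X\Psi(X,Y,a,b)=\Psi(X^{-1},XY,a,Xb).
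\]
\end{lemma}

\begin{proof}
The first assertion is visible from the definitions, and the third follows from the first two. For the second, multiply the $\psi_i$ by $(1-x^2)(1-px^2y^2)$. This factor is unchanged by $(X,Y)\mapsto(XY,Y^{-1})$. The ramified values become $x$, $1$ and $px^3y$. With $\chi=\chi(v)=\pm1$, the unramified values become $(1-\chi y)^{-1}$ times
\begin{equation}\label{values}
1-\chi x^2y,\qquad x(1-\chi y+py^2-px^2y^2),\qquad\chi(1-x^2-px^2y^2)+px^2y .
\end{equation}
The substitution fixes $x^2y$ and interchanges $x^2$ with $px^2y^2$. So it fixes the first and third expressions in \eqref{values}, and it divides the second by $Y$. It multiplies the ramified values by $Y$, $1$ and $Y$. This is the required identity.
\end{proof}

\subsection{Outline of the proof}

The generating series of the first moment is $Z(\Phi;\phi)$ for a simple choice of $\phi$. In section \ref{sec:poisson}, we continue all series whose local functions are close to $\psi_0$. In section \ref{sec:setup}, two functional equations turn the first moment into such a series, which behaves like a shifted moment of eight $L$--functions. These two steps reach every exponent above $1/6$.

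At $1/6$, four of the eight $L$--functions matter. In section \ref{sec:four}, we write the coefficients of a twisted fourth moment as traces of Frobenius. We bound the eigenvalues by passing to extensions of $\F_q$, and we show that their number grows subexponentially. The second fact is the reason that $q$ need not be large. In section \ref{sec:error}, we interpolate between this estimate and the one from section \ref{sec:poisson}. The poles are examined in sections \ref{sec:proof2} and \ref{sec:proof1}.

\section{Poisson summation and a convexity bound}\label{sec:poisson}

Let $r\le8$. A \emph{standard family of order $\rho$} is a family of local functions
\[
\phi_v=(1,\ x+\alpha_v,\ y_1+\dots+y_r+\beta_v),\qquad|\alpha_v|,|\beta_v|\le Mp^{-\rho}.
\]
We always have $1.3\le\rho\le1.4$, and we call $\alpha_v,\beta_v$ the \emph{remainders}. The series
\[
Z_r(X,Y_1,\dots,Y_r)=Z(\Phi;\phi)
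\]
converges absolutely near the origin. Put $\Pi_r=\prod_\mu(1-q\mu^2)$, where $\mu$ runs over the monomials
\[
X,\quad Y_i,\quad XY_i,\quad XY_iY_j,\quad XY_iY_jY_k,\quad X^2Y_iY_jY_k
\]
with distinct indices between $1$ and $r$.

A real vector $(a_0;a_1,\dots,a_r)$ defines the polydisc $|X|<q^{-a_0}$, $|Y_j|<q^{-a_j}$. We call the vector \emph{admissible for order $\rho$} if, for all $K,S,\Phi$ and $M$, the function $\Pi_rZ_r$ is holomorphic on this polydisc and is locally bounded uniformly in the remainders. The admissible vectors form a convex set, which is symmetric in $a_1,\dots,a_r$ and independent of $K$.

Because the bounds are uniform, holomorphy persists when $\Phi$ and the remainders depend holomorphically on parameters, or on the variables themselves. We also need the substitutions
\[
\sigma_0:(X;Y_1,\dots,Y_r)\mapsto(X^{-1};XY_1,\dots,XY_r),\qquad\sigma_1:(X;Y_1,\dots,Y_r)\mapsto(XY_1;Y_1^{-1},Y_2,\dots,Y_r).
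\]
From now on $0<\kappa\le\kappa_0$, where $\kappa_0$ is a sufficiently small absolute constant. Our goal in this section is the following result.

\begin{proposition}\label{convex}
\textup{(i)} The vector $\mathbf a_\kappa=(-\kappa;-\kappa,\frac13+2\kappa,\dots,\frac13+2\kappa)$ is admissible for order $1.35$.

\textup{(ii)} Let $\rho\ge1.36$, and write $R_{Y_1}\phi_v=\lambda_v\phi_v'$ as in Lemma \ref{basis} below. Near any point with $|X|=|Y_1|=1$ and $|Y_j|<q^{-1/3}$ for $j\ge2$, we have
\[
Z(\Phi;\phi)=Y_1^{2g_K-2}\Big({\prod}^*\lambda_v\Big)Z(R_{Y_1}\Phi;\phi').
\]
The same holds with $\hat R_X$ and $X$ in place of $R_{Y_1}$ and $Y_1$.
\end{proposition}

The proof rests on two lemmas.

\begin{lemma}\label{poisson}
If $\sum_v\max|\phi_v-e_{00}|<\infty$, then $Z(\Phi;\phi)=Z(\hat\Phi;\hat\phi)$.
\end{lemma}

\begin{proof}
By absolute convergence, we may assume that $\phi_v=e_{00}$ for almost all $v$. By class field theory, $\Gamma$ is a discrete cocompact subgroup of the restricted product of the $V_v$, and it is its own annihilator. Poisson summation therefore gives the identity up to a constant factor. The choice $\phi_v=e_{00}$ at every place shows that the factor is $1$.
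\end{proof}

\begin{lemma}\label{basis}
Suppose that the exponents of the variables satisfy $a_0,a_1\ge-\kappa$ and $a_j\ge\frac13-\kappa$ for $j\ge2$. Put $Y=Y_1$ and $s=y_2+\dots+y_r$, and let $p$ be large. Up to scalars $1+O(p^{-5/4})$, the standard functions of order $\rho$ are the same as the functions
\[
\Delta\,\Psi(X,Y,\alpha_v',s+\beta_v'),\qquad\alpha_v',\beta_v'=O(p^{-\rho}).
\]
If also $a_0,a_1\le\kappa$ and $\rho\ge1.35$, then $R_{Y_1}\phi_v=\lambda_v\phi_v'$. Here $\phi'$ is standard of order $\rho-\kappa$ in the variables transformed by $\sigma_1$, and
\[
\lambda_v=\frac{1-y_1^2}{1-y_1^{*2}}\big(1+O(p^{-5/4})\big).
\]
The same holds for $\hat R_X$, with $\sigma_0$ and $x$ in place of $\sigma_1$ and $y_1$. All these quantities vary holomorphically.
\end{lemma}

\begin{proof}
The matrix with rows $\Delta\psi_0,\Delta\psi_1,\Delta\psi_2$ is $I+O(p^{-1/2+O(\kappa)})$. Moreover
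\[
\Delta(\psi_0+s\psi_2)=(1,x,y+s)+p^{O(\kappa)}\big(O(p^{-4/3}),O(p^{-3/2}),O(p^{-3/2})\big).
\]
Add a vector of size $O(p^{-\rho})$, expressed in either basis, and divide by the first coordinate. This proves the first assertion. The others follow from it and Lemma \ref{psi}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{convex}]
The function $\prod^*\Delta=\big(\cZ_S(x^2)\cZ_S(y^2)\cZ_S(qx^2y^2)\big)^{-1}$ is holomorphic on the polydisc of $\mathbf a_\kappa$. By Lemma \ref{basis}, it therefore suffices to study
\[
G_\Phi(X,Y,z_1,z_2)=Z\big(\Phi;\Psi(X,Y,z_1\alpha_v',z_2(s+\beta_v'))\big)
\]
at $z_1=z_2=1$. We fix $\alpha_v',\beta_v'=O(p^{-1.35})$, and we fix $Y_2,\dots,Y_r$ of modulus at most $q^{-1/3-2\kappa}$. All the bounds below are uniform in these data. Let $(a_0,a_1,b_1,b_2)$ be the exponents of $(X,Y,z_1,z_2)$, and consider the regions
\[
\Omega_1:\ a_0>\tfrac12,\ a_1\ge0,\ b_1>-\tfrac13,\ b_2>-\tfrac13-2\kappa;\qquad\Omega_2:\ a_0\ge0,\ a_1>\tfrac12,\ b_1>1,\ b_2>1 .
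\]

Near a point of $\Omega_1$, there is an $\epsilon>0$ such that the local function is $O(p^{-1-\epsilon})$ at ramified $\chi$. By \eqref{values}, its value at unramified $\chi$ is
\[
(1-\chi(v)y)^{-1}\prod_{j\ge2}(1-\chi(v)z_2y_j)^{-1}\big(1+O(p^{-1-\epsilon})\big).
\]
Hence \eqref{fe} and \eqref{lind} show that the sum over $\chi\ne\chi_\pm$ converges normally near $\Omega_1$. The terms $\chi_\pm$ become holomorphic after multiplication by $(1-qY^2)\prod_{j\ge2}(1-qz_2^2Y_j^2)$. By Lemmas \ref{psi} and \ref{poisson}, the same argument applies near $\Omega_2$, with the factor $1-qX^2$.

Now apply \eqref{fe} to each term, near $a_1=0$ in $\Omega_1$ and near $a_0=0$ in $\Omega_2$. With Lemma \ref{psi}, this gives
\begin{equation}\label{Gfe}
G_\Phi(X,Y,z_1,z_2)=Y^{2g_K-2}G_{R_Y\Phi}(XY,Y^{-1},Yz_1,z_2)=X^{2g_K-2}G_{\hat R_X\Phi}(X^{-1},XY,z_1,Xz_2).
\end{equation}
Denote these two substitutions again by $\sigma_1$ and $\sigma_0$, and let $\Omega$ be a thin neighbourhood of $\Omega_1\cup\Omega_2$. The sets $\sigma_0\Omega$, $\Omega$, $\sigma_1\Omega$, $\sigma_1\sigma_0\Omega$ lie over four consecutive Weyl chambers of the $(a_0,a_1)$-plane, and they overlap only near the common walls. So \eqref{Gfe} continues $G_\Phi$ to their union. In doing so, we use $R_Y$ and $\hat R_X$ only where they are holomorphic. The poles are removed by the product of the factors
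\[
1-q\mu^2\quad(\mu=X,\ Y,\ XY,\ z_2Y_j,\ z_2XY_j,\ z_2XYY_j)\qquad\text{and}\qquad\mu^2-q\quad(\mu=X,\ Y,\ XY).
\]

Take $a=\frac12+\kappa$, $b_1=-\frac a3-\kappa$ and $b_2=-\frac{2a}3-\kappa$. The union contains the three points
\[
(a,0,b_1,b_2),\qquad(-a,a,b_1,b_2+a),\qquad(0,-a,b_1+a,b_2+a).
\]
Their average with weights $\frac13-\frac\kappa a$, $\frac13$, $\frac13+\frac\kappa a$ is $(-\kappa,-\kappa,0,0)$. By convexity, the Taylor series of $G_\Phi$ times the factors above converges there. The factors $\mu^2-q$ have no zeros in the corresponding polydisc, so (i) follows.

The identities \eqref{Gfe} persist by analytic continuation. Lemma \ref{basis} turns them into (ii).
\end{proof}

Average the permutations of $\mathbf a_\kappa$, with $\kappa$ small. We find that $(a_0;a_1,\dots,a_r)$ is an interior point of the admissible set whenever
\begin{equation}\label{hull}
a_0\ge0\qquad\text{and}\qquad\sum_{j=1}^r\max\big(0,\tfrac13-a_j\big)<\tfrac13 .
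\end{equation}
When $r=3$, the functional equations carry us past the boundary of this region.

\begin{corollary}\label{three}
For $r=3$ and order $1.4$, the point $(0;0,\frac13,\frac13)$ is interior to the admissible set.
\end{corollary}

\begin{proof}
Let $\nu>0$ be a small absolute constant, and put $b=\frac13-\nu$. By Proposition \ref{convex}(i) and \eqref{hull}, the segment from $(0;0,\frac13+\nu,\frac13+\nu)$ to $(0;3\nu,b,b)$ is interior to the set of vectors admissible for order $1.35$. Near this segment, $\Pi_3$ has no zeros. The factors $\prod^*\lambda_v$ are holomorphic there, because the poles in $\cZ_S(y_1^{*2})/\cZ_S(y_1^2)$ and in $\cZ_S(x^{*2})/\cZ_S(x^2)$ cancel.

The first endpoint is fixed by $\sigma_0$ and $\sigma_1$. So Proposition \ref{convex}(ii) continues $Z_3$ holomorphically along the images of the segment under $\sigma_1$ and $\sigma_0\sigma_1$. It follows that
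\[
(0;3\nu,b,b),\qquad(3\nu;-3\nu,b,b),\qquad(-3\nu;0,b+3\nu,b+3\nu)
\]
are interior points for order $1.4$. Their mean is $(0;0,\frac13,\frac13)$.
\end{proof}

\section{Setup of the problem}\label{sec:setup}

The sum in Theorem \ref{thm2} is the coefficient of $t^{2n}$ in $F(t,1)$, where
\[
F(t,Y)=\sum_{\chi\in\Gamma}\Phi(\chi)\,t^{c(\chi)}\cL(y,\chi).
\]
Throughout, $Y$ lies in a sufficiently thin annulus about the unit circle. We write $|t|=q^{-w}$ and $\tau=tY$.

The local function of $F$ is $\phi_v=(1-y^2)^{-1}(1,\,t-ty^2,\,y)$. Hence
\begin{equation}\label{first}
F(t,Y)=\cZ_S(y^2)\,Z_1(\sqrt q\,t,Y),
\end{equation}
where $Z_1$ is formed with $\Phi_1=\Phi\prod_{v\in S}\phi_v$, $\alpha_v=-ty^2$ and $\beta_v=0$. By Proposition \ref{convex}(i), this continues $F$ to a neighbourhood of $w\ge\frac12$. For smaller $w$ we use a second expression.

\begin{lemma}\label{reflect}
Near $w=\frac12$ we have
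\begin{equation}\label{second}
F(t,Y)=\mathcal N(t,Y)\,Z_8(Y,Y_1,\dots,Y_8),
\end{equation}
where $Z_8$ is formed with $\Phi_2=R_{\sqrt q\,\tau}\hat R_{\sqrt q\,t}\Phi_1$, and
\begin{equation}\label{leaves}
(y_1,\dots,y_8)=\big(\tau t^2,\ 1/(q\tau),\ \tau t^4,\ \tau^3t^2,\ \tau t^6,\ \tau^3t^4,\ \tau^3t^4,\ \tau^5t^2\big),
\end{equation}
\[
\mathcal N(t,Y)=(qt\tau)^{2g_K-2}\,\frac{\cZ_S(y^2)\,\cZ_S(q^{-2}t^{-2})\,\cZ_S(q^{-2}\tau^{-2})\,E(t,Y)}{\cZ_S(t^2)\,\cZ_S(\tau^2)\,\cZ_S(t^2\tau^2)\,\cZ_S(t^4\tau^2)\,\cZ_S(t^2\tau^4)} .
\]
In a neighbourhood of $0.16\le w\le\frac12$, the remainders of $Z_8$ are holomorphic and of order $1.4$, the function $\Phi_2$ is holomorphic, and $E$ is an absolutely convergent Euler product without zeros.
\end{lemma}

\begin{proof}
Apply Proposition \ref{convex}(ii) to \eqref{first} twice, first with $\hat R_{\sqrt q\,t}$ and then with $R_{\sqrt q\,\tau}$. Put $\pi=1/p$. By \eqref{R}, the first operator sends $(1,t-ty^2,y)$ to $(1-\pi^2t^{-2})^{-1}$ times
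\begin{equation}\label{once}
\Big(1-t^2+\pi\tau^2-\pi^2Y^2,\ \ \frac\pi t(1-t^2-\tau^2+\pi\tau^2),\ \ \tau(1-\pi^2t^{-2})\Big).
\end{equation}
The second sends \eqref{once} to $(1-\pi^2\tau^{-2})^{-1}(N_0,N_1,N_2)$. With $N=1-t^2-\tau^2$, the entries are
\begin{align*}
N_0&=N+\pi(t^2+\tau^2)-\pi^2\tau^2+\pi^3(Y^2-t^{-2}),\\
N_1&=y(1-\pi^2\tau^{-2})(N+\pi\tau^2),\\
N_2&=\tau t^2+\frac\pi\tau(N-\tau^4)+\pi^2\tau(1+Y^2-t^{-2}).
\end{align*}
In the stated range, it follows that
\[
\frac{N_1}{N_0}=y+O(p^{-1.4}),\qquad\frac{N_2}{N_0}=\frac\pi\tau+\tau t^2\big(1+(t^2+\tau^2)+(t^2+\tau^2)^2\big)+O(p^{-1.4}),
\]
\[
N_0=(1-t^2)(1-\tau^2)(1-t^2\tau^2)(1-t^4\tau^2)(1-t^2\tau^4)\big(1+O(p^{-5/4})\big).
\]
The last formula gives $\mathcal N$. Near $w=\frac12$, every monomial in \eqref{leaves} other than $y_2$ has exponent greater than $1.4$. Moving these monomials out of the remainder does not change the series, and we obtain \eqref{second}.
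\end{proof}

When $|Y|=1$, the variables of $Z_8$ have exponents
\begin{equation}\label{aw}
\mathbf a(w)=\big(0;\ 3w-\tfrac12,\ \tfrac12-w,\ 5w-\tfrac12,\ 5w-\tfrac12,\ 7w-\tfrac12,\ \dots,\ 7w-\tfrac12\big).
\end{equation}
This vector satisfies \eqref{hull} for $\frac16<w<\frac12$. At $w=\frac16$ it equals $(0;0,\frac13,\frac13,\frac13,\frac23,\frac23,\frac23,\frac23)$, which does not. The next two sections deal with this point.

\section{Contribution from four $L$--functions}\label{sec:four}

Here $\bX=(X,Y_1,\dots,Y_4)$ has exponents $(a_0;a_1,\dots,a_4)$. A \emph{basis function} on $\prod_{v\in S}V_v$ is a product of functions $e_{ij}$. This section is devoted to the following proposition.

\begin{proposition}\label{four}
There are local functions $H_v=(H_0,H_1,H_2)$, whose entries are power series in $\bX$, and an absolute constant $A$, with the following properties.

\textup{(i)} Let $p$ be large. If $a_0,a_1\ge-\kappa_0$ and $a_2,a_3,a_4\ge\frac13-\kappa_0$, then the series converge and $H_v/H_0$ is standard of order $1.4$. If all $a_i\ge\frac1{100}$, then they converge and $H_0=1+O(p^{-1.02})$.

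\textup{(ii)} For each $K$ there are a set $S_0$ of two places and a nonzero polynomial $Q(X,Y_1,Y_2,Y_3)$ such that, for every $S\supseteq S_0$ and every basis function $e$, the series $Q\cdot Z(e;H)$ is holomorphic and $O_K(A^{d(S)})$ on the polydisc of
\[
\mathbf b=\big(\tfrac1{100};\tfrac1{100},\tfrac1{100},\tfrac1{100},\tfrac{51}{100}\big).
\]
\end{proposition}

\subsection{Facts about Nichols algebras}

To a finite graph we attach the complex Nichols algebra with one generator for each vertex and the following diagonal braiding: $q_{aa}=-1$, $q_{ab}=\sqrt{-1}$ if $a,b$ are adjacent, and $q_{ab}=1$ otherwise. Let $\mathfrak B$ be the algebra of the star with centre $0$ and leaves $1,2,3,4$. Let $\cB(\bX)=\sum_\gamma\dim\mathfrak B_\gamma\,\bX^\gamma$ be its Hilbert series. We write $\preceq$ for coefficientwise inequality and $\Tor_{m,\gamma}$ for the part of $\Tor_m(\C,\C)$ of multidegree $\gamma$. We use four known facts.

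\begin{enumerate}
\item[(a)] The series $\cB$ converges on the unit polydisc. Indeed, $\dim\mathfrak B_\gamma$ is the rank of the quantum symmetrizer, so it is at most the rank for a generic parameter. The generic rank is $\dim U(\mathfrak n^+)_\gamma$ for the affine Lie algebra $D_4^{(1)}$ \cite[33.1.3]{Lu}, whose root multiplicities are bounded.

\item[(b)] The algebras of the graphs $A_2$, $A_3$ and $D_4$ are finite dimensional. The first has top degree $4$. The defining relations of the second all have even degree. See \cite[\S4]{AA}.

\item[(c)] For any graph, the algebra has a PBW basis on homogeneous generators $\xi$ of height $2$ or $\infty$ \cite{Kh}. The associated graded algebra is a skew polynomial ring modulo the squares of some generators. The spectral sequence of this filtration gives
\[
\sum_{m,\gamma}\dim\Tor_{m,\gamma}\,s^m\bX^\gamma\preceq\prod_\xi\big(1-s\bX^{\deg\xi}\big)^{-1}.
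\]

\item[(d)] Let $\mathbb A^\gamma$ be the space of tuples $(f_a)$ of monic polynomials of degrees $\gamma_a$. Consider the intersection complex of the local system $\sqrt{\prod\Res(f_a,f_b)}$, the product being over the edges. Over $\C$, its stalk at the origin $(T^{\gamma_a})_a$ has cohomology $\Tor_{m,\gamma}$ in degree $-m$. See \cite[\S3.3]{KS} and \cite[\S6.3]{SW}.
\end{enumerate}

We use $\overline{\mathbb Q}_\ell\cong\C$ as coefficients, and we use the theory of weights \cite{BBD}. Intersection complexes are perverse and are twisted to have weight $0$. Frobenius traces on a space of dimension $|\gamma|$ are multiplied by $(-1)^{|\gamma|}$.

All dimensions below may be computed over $\C$. To see this, order the roots. Each sheaf then comes from a local system of order two on the complement of diagonals and marked points. The pointed curve lifts to characteristic zero, this complement has a relative normal crossings compactification, and the local system is tame because $q$ is odd. Hence direct images, intermediate extensions and cohomology commute with specialization. We return to unordered roots by taking invariants.

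Over $\F_{q^m}$, a Frobenius trace has the form $\sum_in_i\theta_i^m$, with distinct $\theta_i$ and integers $n_i$. We call $\sum|n_i|$ its \emph{length}. Length is subadditive and submultiplicative. We denote by ${}^\vee$ the ring involution $\theta_i\mapsto\theta_i^{-1}$. Finally, $\mathcal G$ denotes a power series with nonnegative coefficients that converges on the unit polydisc and is independent of $K$. It may change from line to line.

\subsection{The local factors}

Let $\gamma=(n;k_1,\dots,k_4)$, $k=\sum k_j$ and $\bar\gamma=(n,k)\bmod2$. For monic $f$, put $\Res(f,h)=\prod_{f(z)=0}h(z)$. Given $c=(i,j)\in\{0,1\}^2$, let $\cI_{c,\gamma}$ be the intersection complex on $\mathbb A^\gamma$ attached to the square root of
\[
\varrho_c=\Res(f_1f_2f_3f_4,\,T^if_0)\,f_0(0)^j .
\]
Let $\jmath$ be the inclusion of the open set where no $f_a$ vanishes at $0$. It is affine, so $\cJ_{c,\gamma}=R\jmath_*\jmath^*\cI_{c,\gamma}$ is perverse.

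Let $h_c(\gamma)$ and $t_c(\gamma)$ be the traces of $\cI_{c,\gamma}$ and $\cJ_{c,\gamma}$ at the origin, over the residue field of $v$. Define operators on the functions on $V_v$ by
\[
\sH e_c=\sum_\gamma h_c(\gamma)\bX^\gamma e_{c+\bar\gamma},\qquad\sT e_c=\sum_\gamma t_c(\gamma)\bX^\gamma e_{c+\bar\gamma},
\]
and put $H_v=\sH e_{00}$. Multiplying all roots by a nonsquare $u$ multiplies $\varrho_{00}$ by $u^{nk}$. So $h_{00}(\gamma)=0$ when $nk$ is odd, and $H_v$ has no $e_{11}$ component.

\begin{proof}[Proof of Proposition \ref{four}\textup{(i)}]
By purity and (d),
\begin{equation}\label{pure}
|h_{00}(\gamma)|\le\sum_m\dim\Tor_{m,\gamma}\,p^{-m/2}.
\end{equation}
The terms $m=0,1$ contribute exactly $(1,x,y_1+\dots+y_4)$ to $H_v$. By (c), the terms with a given $m$ contribute at most $(p^{-1/2}\Sigma)^m$, where $\Sigma=\cB(|\bX|)-1$. If all $a_i\ge\frac1{100}$, then $\Sigma\ll p^{-1/100}$ by (a). This proves the second assertion.

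For the first assertion, write $k'=k_2+k_3+k_4$. By (b), a nonzero word in $\mathfrak B$ has at most four consecutive letters from $\{0,1\}$. So $\mathfrak B_\gamma\ne0$ implies $|\gamma|\le4+5k'$, and hence $|\bX^\gamma|\le p^{4\kappa_0-k'/4}$. With (a), this gives $\Sigma\ll p^{4\kappa_0}$.

Thus the terms $m\ge3$ contribute $O(p^{-3/2+12\kappa_0})$, and so do the terms with $m=2$ and $k'\ge2$. The terms with $m=2$ and $k'\le1$ come from relations of an algebra of type $A_3$. They have even degree by (b), so they affect only $H_0$, and they contribute $O(p^{-1+8\kappa_0})$. The assertion follows.
\end{proof}

To treat general $c$, add a vertex to the star. Join it to the leaves if $i=1$, and to the centre if $j=1$. Give it a linear polynomial, and translate the root of that polynomial to $0$. Then (d) describes the stalks of $\cI_{c,\gamma}$, up to a shift by one.

Let $\cB_c$ be the generating series of the PBW generators that have degree one in the new vertex. It has constant term $1$, and $\cB_c\preceq\cB^2$. If $z$ is the new variable, the new Hilbert series is $\cB(1+z\cB_c+\cdots)$. Its reciprocal is the Euler characteristic of $\Tor$. Using (a) and (c), we conclude that the stalks of $\cI_{c,\gamma}$ at the origin satisfy
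\begin{equation}\label{stalks}
\sum_\gamma(\text{total dimension})\,\bX^\gamma\preceq\mathcal G,\qquad\sum_\gamma(\text{Euler characteristic})\,\bX^\gamma=\cB_c/\cB .
\end{equation}
For $c=(0,0)$, the second series is $1/\cB$.

The next lemma is modelled on the composition series of a Verma module, in the picture of \cite{BFS}.

\begin{lemma}\label{verma}
There are Frobenius modules $P_c(\gamma)$, of weights $\ge0$ and dimension at most $\dim\mathfrak B_\gamma$, such that $\cJ_{c,\gamma}$ has the same composition factors as
\[
\bigoplus_{\gamma'\le\gamma}P_c(\gamma')\otimes\cI_{c+\bar\gamma',\,\gamma-\gamma'}.
\]
Here $\mathbb A^{\gamma-\gamma'}$ is embedded in $\mathbb A^\gamma$ by $(f_a)\mapsto(T^{\gamma_a'}f_a)$. The operator $\sP e_c=\sum_\gamma(-1)^{|\gamma|}\operatorname{tr}(P_c(\gamma))\bX^\gamma e_{c+\bar\gamma}$ has constant term $1$ and satisfies
\begin{equation}\label{HP}
\sT=\sH\sP,\qquad\sH\sP^\vee=1,\qquad\sH^\vee\sP=1 .
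\end{equation}
\end{lemma}

\begin{proof}
Let $P_c(\gamma)$ be the sum of the composition factors of $\cJ_{c,\gamma}$ that are supported at the origin. Its weights are $\ge0$, because $R\jmath_*$ does not lower weights.

Consider the stratum of $\mathbb A^\gamma$ on which the orders of vanishing at $0$ are exactly $\gamma'$. Along it, the multiplication map $\mathbb A^{\gamma'}\times\mathbb A^{\gamma-\gamma'}\to\mathbb A^\gamma$ is \'etale. Up to squares, $\varrho_c$ pulls back to the external product of $\varrho_c$ and $\varrho_{c+\bar\gamma'}$, times a unit that equals $1$ on the stratum. So the composition factors whose generic point lies in this stratum are those of $P_c(\gamma')\otimes\cI_{c+\bar\gamma',\gamma-\gamma'}$. Taking traces at the origin gives $\sT=\sH\sP$.

Verdier duality gives the same description of $\jmath_!\jmath^*\cI_{c,\gamma}$, with the dual modules. For $\gamma\ne0$, this sheaf vanishes at the origin. Hence $\sH\sP^\vee=1$, and applying ${}^\vee$ gives the last identity. Taking Euler characteristics instead of traces, and using \eqref{stalks}, we get
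\[
\cB=\sum_\gamma\dim P_c(\gamma)\,\bX^\gamma\,\cB_{c+\bar\gamma}.
\]
Each $\cB_{c+\bar\gamma}$ has nonnegative coefficients and constant term $1$. So $\dim P_c(\gamma)\le\dim\mathfrak B_\gamma$.
\end{proof}

\subsection{The global series}

Fix two places $S_0=\{v_0,v_1\}$, a set $S\supseteq S_0$, and a basis function $e=\prod_{v\in S}e_{i_vj_v}$. Put $B_1=\sum i_vv$ and $B_2=\sum j_vv$. Let $\mathcal C^{(\gamma)}$ be the variety of tuples $(D_0,\dots,D_4)$ of effective divisors of degrees $\gamma$. Let $O$ be the open set of tuples that avoid $S$.

Over $\mathcal C^{(\gamma)}$, consider the stack of square roots of the line bundle $\mathcal O(D_0+B_1)$. It is proper and \'etale. A geometric fibre is either empty or consists of $4^{g_K}$ points, each with automorphism group $\pm1$. The rational points of a fibre are the classes $\chi\in\Gamma$ whose divisor is congruent to $D_0+B_1$ modulo $2$.

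Take the norm of the canonical section of $\mathcal O(D_0+B_1)$ along $D_1+\dots+D_4+B_2$. At a place common to $B_1$ and $B_2$, we first divide the section by $\varpi$. This norm is a section of the square of a line bundle, so its square root defines a local system on a dense open set of the stack. Let $\cK$ be the direct image on $\mathcal C^{(\gamma)}$ of its intersection complex. Let $\cK_*$ be the extension of $\cK|_O$ by direct image where a divisor meets $v_0$, and by zero where a divisor meets $S\setminus\{v_0\}$.

Near a rational point, $\mathcal C^{(\gamma)}$ is \'etale locally a product of Weil restrictions of spaces $\mathbb A^{\gamma_v}$, where $\gamma_v$ records the multiplicities at $v$. Our norm is the product of the norms of the functions $\varrho_{c_v}$, times a unit. Here $c_v=(i_v,j_v)$ for $v\in S$, and $c_v=(0,0)$ otherwise. At the point $\chi$, the unit has quadratic character $\prod_ve_{c_v+\bar\gamma_v}(\chi)$.

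Intersection complexes commute with \'etale pullback, external products and tensoring by local systems. So, as in \cite{Sa}, the trace is a product of local traces and of this character. The trace formula now shows that the coefficients of $\bX^\gamma$ in
\begin{equation}\label{traces}
\tfrac12Z^\sharp:=\tfrac12Z\Big(\prod_{v\in S}\sH_v\,e;\,H\Big)\qquad\text{and}\qquad\tfrac12Z(\sT_{v_0}e;\,H)
\end{equation}
are the traces of Frobenius on the cohomology of $\cK$ and of $\cK_*$, respectively.

\begin{lemma}\label{betti}
\textup{(i)} The cohomology of $\cK_*$ is concentrated in degree $0$, and
\[
\sum_\gamma\dim H^0(\mathcal C^{(\gamma)},\cK_*)\,\bX^\gamma\preceq4^{g_K}\cB^{\,2g_K-2+d(S)}.
\]

\textup{(ii)} The total Betti numbers of $\cK$ have generating series $\preceq\mathcal G^{\,g_K+d(S)}$.
\end{lemma}

\begin{proof}
(i) By the local product structure, the two extensions that define $\cK_*$ commute. Both are taken along affine open immersions, so $\cK_*$ is perverse. Its cohomology is the ordinary cohomology of the affine variety of tuples avoiding $v_0$. It is also the compactly supported cohomology of the affine variety of tuples avoiding $S\setminus\{v_0\}$. By Artin's vanishing theorem, it is zero in positive and in negative degrees.

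The dimension of $H^0$ is therefore an Euler characteristic, which we compute from the stalks. By \eqref{HP}, the entries of $\sT$ have the same virtual dimensions as those of the identity. So the stalks outside $O$ have Euler characteristic $0$. On $O$, the Euler characteristic of a stalk is a product of coefficients of $1/\cB$, one for each point of the curve, times the number of square roots. That number is $0$ or $4^{g_K}$, according to the parity of $n$. The curve $\mathcal C\setminus S$ has Euler characteristic $2-2g_K-d(S)$. Integrating the products over its symmetric powers gives $(1/\cB)^{2-2g_K-d(S)}$, which proves (i).

(ii) We may extend $\F_q$ until all places of $S$ are rational, and take one of them as $v_0$. Since $\cK$ is pure and $\mathcal C^{(\gamma)}$ is projective, eigenvalues in different degrees cannot cancel. So the total Betti number is the length of the corresponding coefficient of $\frac12Z^\sharp$. By \eqref{HP} we have $\sT\sH^\vee\sP^\vee=1$, and hence
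\[
Z^\sharp=Z\Big(\sT_{v_0}\sH_{v_0}^\vee\sP_{v_0}^\vee\prod_{v\in S}\sH_v\,e;\,H\Big).
\]
Expand the function to the right of $\sT_{v_0}$ in basis functions. By \eqref{stalks} and Lemma \ref{verma}, the lengths of the entries of $\sH$, $\sH^\vee$ and $\sP^\vee$ are $\preceq\mathcal G$. Part (i) bounds the lengths of the remaining factors.
\end{proof}

\begin{proof}[Proof of Proposition \ref{four}\textup{(ii)}]
Put $d=d(v_0)$ and $Q=\det\sP_{v_0}|_{Y_4=0}$. By Lemma \ref{verma} and (b), the entries of $\sP_{v_0}|_{Y_4=0}$ are polynomials. So $Q$ is a polynomial with constant term $1$. We now extend the constant field to $\F_{q^m}$, with $m\equiv1\pmod d$, so that $v_0$ remains a single place. A subscript $m$ indicates this extension.

First set $Y_4=0$. Only finitely many of the modules $P_c(\gamma)$ with $k_4=0$ are nonzero. So the weights of $\cJ_{c,\gamma}$, and hence those of $\cK_*$, are bounded above independently of $\gamma$ and $S$. By Lemma \ref{betti}(i) and Deligne's theorem, the same is true for the cohomology of $\cK_*$. Moreover $Q\cdot1=\sT_{v_0}\operatorname{adj}(\sP_{v_0})\sP_{v_0}^\vee$. Thus there is a constant $\Lambda=\Lambda(K)$ such that, for every set $S'\supseteq S$ of places of $K\F_{q^m}$ and every basis function $e'$,
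\begin{equation}\label{weight1}
[\bX^\gamma]\;Q_mZ_m(e';H)\ll q^{m\Lambda}\qquad(k_4=0).
\end{equation}
The implied constant depends only on $K$, $\gamma$ and $d(S')$.

Next let $k_4$ be arbitrary. In the coefficient of $Y_4^{k_4}$ in $Z_m^\sharp$, fix the set of places outside $S$ that contribute a positive power of $Y_4$, and adjoin it to $S$. If this set has degree $l\le k_4$, there are $O(q^{ml})$ choices for it. By \eqref{pure}, its local coefficients contribute $O(q^{-ml/2})$. The local coefficients at $S$ are $O(1)$, by purity. Hence \eqref{weight1} gives
\begin{equation}\label{weight2}
[\bX^\gamma]\;Q_mZ_m^\sharp\ll_{K,S,\gamma}q^{m(\Lambda+k_4/2)}.
\end{equation}

The left side of \eqref{weight2} has the form $\sum n_i\theta_i^m$. Group the terms according to the value of $\theta_i^d$. Since \eqref{weight2} holds for all $m\equiv1\pmod d$, each group with $|\theta_i|>q^{\Lambda+k_4/2}$ sums to zero for these $m$. At $m=1$ we therefore have
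\[
\big|[\bX^\gamma]\,QZ^\sharp\big|\le q^{\Lambda+k_4/2}\sum_i|n_i| .
\]
By Lemma \ref{betti}(ii), the lengths $\sum|n_i|$ are dominated by the coefficients of a fixed polynomial times $\mathcal G^{\,g_K+d(S)}$. Since $q\ge3$, it follows that on the polydisc of $\mathbf b$,
\[
QZ^\sharp\ll_K\mathcal G(3^{-1/100},\dots,3^{-1/100})^{d(S)}.
\]

Finally, $e=\prod_{v\in S}\sH_v\sP_v^\vee\,e$. The modules in $\sP_v^\vee$ have weights $\le0$, so its entries are bounded by $\cB(3^{-1/100},\dots,3^{-1/100})$. This gives the bound for $Q\cdot Z(e;H)$.
\end{proof}

\section{Error from the remainders}\label{sec:error}

We now pass from the functions $H_v$ to an arbitrary standard family.

\begin{proposition}\label{sub}
For $r=8$ and order $1.4$, the point $\mathbf a(\frac16)=(0;0,\frac13,\frac13,\frac13,\frac23,\frac23,\frac23,\frac23)$ is interior to the admissible set.
\end{proposition}

\begin{proof}
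Fix $\alpha_v,\beta_v=O(p^{-1.4})$, and introduce one more variable $z$. Put
\[
\varepsilon_v=(0,\ z\alpha_v,\ y_5+\dots+y_8+z\beta_v),\qquad\widetilde Z(X,Y_1,\dots,Y_8,z)=Z(\Phi;\,H_v/H_0+\varepsilon_v).
\]
We find two polydiscs on which $\Pi_8Q\widetilde Z$ is holomorphic, with bounds that are uniform in $\alpha_v,\beta_v$.

The first has exponents $(\mathbf a_\kappa,-\frac1{20})$. On it, the family is standard of order $1.35$ by Proposition \ref{four}(i). So Proposition \ref{convex}(i) applies.

The second has exponents $(\mathbf b,\eta,\eta,\eta,\eta,\eta)$, where $\eta\ge2$ is an absolute constant with $3^{\eta-2}\ge A$. Expand the product over $v$ according to the finite set $S'$ of places at which $\varepsilon_v$ is chosen. The products of the factors $H_0^{-1}$ are bounded, by Proposition \ref{four}(i). Proposition \ref{four}(ii), applied to $S\cup S'$, then gives
\[
Q\widetilde Z\ll\sum_{S'}\prod_{v\in S'}O\big(A^{d(v)}|v|^{-\eta}\big)\le\prod_v\big(1+O(|v|^{-2})\big)<\infty .
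\]

Let $\theta>0$ be a small absolute constant, and take $\kappa=\theta/50$. Combine the two vectors of exponents, with weights $1-\theta$ and $\theta$. The result satisfies
\[
a_0=a_1\le-\frac\theta{200},\qquad a_2=a_3=(1-\theta)\Big(\frac13+\frac\theta{25}\Big)+\frac\theta{100},\qquad a_4=a_2+\frac\theta2,\qquad a_5,\dots,a_8\le\frac12,
\]
and the exponent of $z$ is negative. So we may put $z=1$. On the resulting polydisc, the first assertion of Proposition \ref{four}(i) applies. We may therefore replace $\alpha_v$ and $\beta_v$ by
\[
\alpha_v+x-H_1/H_0\qquad\text{and}\qquad\beta_v+y_1+\dots+y_4-H_2/H_0 .
\]
This turns $\widetilde Z$ into $Z_8$. Hence $Q\,\Pi_8Z_8$ is holomorphic on the polydisc of $(a_0;a_1,\dots,a_8)$.

It remains to remove $Q$. Each Taylor coefficient of $\Pi_8Z_8$ in $Y_4,\dots,Y_8$ is a finite combination, with polynomial coefficients, of series $\Pi_3Z_3$ formed with a larger set $S$. The vector $(a_0;a_1,a_2,a_3)$ is within $O(\theta)$ of $(0;0,\frac13,\frac13)$. So, by Corollary \ref{three}, these coefficients are holomorphic on its polydisc. Thus every Taylor coefficient of $Q\,\Pi_8Z_8$ is divisible by $Q$. Since $Q$ does not involve $Y_4,\dots,Y_8$, the function itself is divisible by $Q$. Division by a fixed polynomial preserves locally uniform bounds, by the maximum principle. So $(a_0;a_1,\dots,a_8)$ is admissible.

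Finally, average over the permutations of $a_2,a_3,a_4$. Their mean is $a_2+\frac\theta6\le\frac13-\frac\theta{10}$. We obtain an admissible vector that is strictly smaller than $\mathbf a(\frac16)$ in every coordinate.
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{sec:proof2}

By \eqref{hull} and Proposition \ref{sub}, there is an absolute $\delta>0$ such that $\mathbf a(w)$ is interior to the admissible set for $\frac16-2\delta\le w<\frac12$. We may assume that $\frac16-2\delta>0.16$. Then \eqref{first} and \eqref{second} continue $F$ meromorphically to the product of the disc $|t|<q^{-1/6+2\delta}$ and a thin annulus about $|Y|=1$. We now locate its poles.

The factor $\cZ_S(y^2)$ has poles along $Y=\pm1$. These are not poles of $F$, since $F$ is holomorphic for small $t$. For $w\ge\frac12$, the only other possible poles come from the factors $1-q^2t^2$ and $1-q^2Y^2t^2$ of $\Pi_1$.

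For $0.16<w<\frac12$, the other poles of $\mathcal N$ are at the zeros of $\cZ(t^2)\cZ(\tau^2)$. By \eqref{aw}, the factors $1-q\mu^2$ of $\Pi_8$ that can vanish in this range are the following; recall that $X=Y$.
\[
\begin{array}{c|c|c}
\mu&q\mu^2&w\\\hline
Y_1,\ XY_1&q^2Y^2t^6,\ \ q^2Y^4t^6&1/3\\
XY_1Y_2&qY^2t^4&1/4\\
Y_3,\ XY_3,\ Y_4,\ XY_4&q^2Y^{2k}t^{10}\quad(k=1,2,3,4)&1/5\\
XY_1Y_3,\ XY_1Y_4&q^3Y^6t^{16},\ \ q^3Y^{10}t^{16}&3/16
\end{array}
\]
All the remaining factors vanish only for $w\le2/13$. The second row gives no pole, because $\mathcal N$ contains $\cZ_S(t^2\tau^2)^{-1}$, which is divisible by $1-qY^2t^4$.

At $Y=1$, the third row allows a pole of order $4$. We show that the order is at most $3$. Let $E_\pm$ be the terms of $Z_8$ with $\chi=\chi_\pm$. For fixed $\Phi$ and fixed remainders, $E_\pm$ does not depend on $X$. It equals $\prod_j\cZ_S(\pm y_j)$ times a function that is holomorphic when all $|Y_j|<1$. If also $|X|<q^{-1/2}$, then $Z_8-E_+-E_-$ is holomorphic, by \eqref{lind}. Hence $Z_8-E_+-E_-$ has no pole along $qY_j^2=1$ in any admissible polydisc with $a_1,\dots,a_8\ge0$. By \eqref{hull}, the points with $w=\frac15$ lie in such a polydisc.

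Put $h=1-Y^2$ and $\ell_k=1-q^2Y^{2k}t^{10}$, and let $t_0^{10}=q^{-2}$. Near $(t_0,1)$ we have shown that
\begin{equation}\label{split}
hF=\frac{\mathcal A}{\ell_1\ell_3}+\frac{\mathcal A'}{\ell_2\ell_4},\qquad\mathcal A=h\,\ell_1\ell_3\,\mathcal N\cdot(E_++E_-),
\end{equation}
where $\mathcal A$ and $\mathcal A'$ are holomorphic. Denote their values at $(t_0,1)$ by $\mathcal A_0$ and $\mathcal A_0'$.

Use $\ell_0$ and $h$ as local coordinates. Then $\ell_k=\ell_0+kh$ to first order. Since $\ell_1\ell_2\ell_3\ell_4F$ is holomorphic, $h$ divides $\mathcal A\ell_2\ell_4+\mathcal A'\ell_1\ell_3$. The quadratic terms give $\mathcal A_0'=-\mathcal A_0$, and then
\[
\ell_1\ell_2\ell_3\ell_4F=\mathcal A_0(2\ell_0+5h)+\text{terms of higher order}.
\]
Setting $h=0$, we obtain
\begin{equation}\label{triple}
F(t,1)=2\mathcal A_0\,\ell_0^{-3}+O(\ell_0^{-2}).
\end{equation}

We conclude that $F(t,1)$ is a meromorphic function of $u=t^2$ in the disc $|u|<q^{-1/3+4\delta}$. Its possible poles, and upper bounds for their orders, are as follows.
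\[
\begin{array}{c|ccccc}
\text{pole}&u=q^{-2}&u^3=q^{-2}&u=\omega^{-1}&u^5=q^{-2}&u^8=q^{-3}\\\hline
\text{order}&2&2&2m_\omega&3&2
\end{array}
\]
Express the coefficient of $u^n$ by Cauchy's formula, and enlarge the contour to $|u|=q^{-1/3+2\delta}$. The residues give the five terms of Theorem \ref{thm2}. The remaining integral is $O(q^{2n(1/6-\delta)})$. \qed

\section{Proof of Theorem \ref{thm1}}\label{sec:proof1}

Take $K=\F_q(T)$, and let $\Phi$ be the indicator function of the class of $T$ in $V_\infty$. The characters with $\Phi(\chi)=1$ and $c(\chi)=2g+2$ are exactly the $\chi_D$ with $D\in\mathcal H_{2g+1}$. So Theorem \ref{thm2}, with $n=g+1$, gives an expansion of the required shape. Its first term must agree with the known main term \cite[Theorem 1.1]{J1}.

By \eqref{triple}, it remains to show that $\mathcal A_0\ne0$ at $t_0=q^{-1/5}$. At this point $E_-$ is holomorphic, so it does not contribute to $\mathcal A_0$. In $\mathcal NE_+$, the factors $\cZ_S(y^2)$, $\cZ_S(y_3)$ and $\cZ_S(y_4)$ have simple poles, which cancel $h$, $\ell_1$ and $\ell_3$. Every other zeta factor is evaluated at some $q^{-k/5}$ with $2\le k\le8$ and $k\ne5$, so it is finite and nonzero. The remaining Euler products converge absolutely, and they are nonzero when $S$ is large. Hence $\mathcal A_0$ is a nonzero multiple of $\Phi_2(\chi_+)$.

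The number $\Phi_2(\chi_+)$ is a product over $v\in S$. At each place, the operator $R_{\sqrt q\,\tau}$ contributes $(1-t)/(1-t^4)\ne0$. At a finite place, we have $\pi=t^5$ in \eqref{once}. So the other factor is a positive multiple of
\[
1+t-t^2+t^7-t^9-t^{10},
\]
which is positive for $0<t<1$. At infinity, the local function is $t$ times the indicator of the class of $T$. When we apply $\hat R_{\sqrt q\,t}$ and evaluate at the trivial class, the two ramified characters cancel. What remains is
\[
\frac t4\Big(\frac{1-t}{1-t^4}-\frac{1+t}{1+t^4}\Big)=\frac{t(t^4-t)}{2(1-t^8)}\ne0 .
\]
Therefore $F(t,1)$ has a pole of order exactly $3$ at $t=q^{-1/5}$. This means that the mean over $g$ modulo $5$ of the coefficient of $g^2$ in $R_2$ is nonzero. \qed

\begin{remark}
The same residue computation at $t=q^{-1/3}$ produces the Euler product
\[
\prod_P\Big(1-\frac{|P|^{4/3}+|P|^{2/3}+|P|^{1/3}+1}{(|P|^{4/3}+|P|)^2}\Big),
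\]
and it recovers the leading coefficient of the polynomial $R$ in \cite{Fl}. This gives an independent check on Lemma \ref{reflect}.
\end{remark}

\end{document}
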